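\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem*{de*}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
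\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rips}{Rips}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Asymptotic expanders and coarse assembly]{On the coarse Baum--Connes conjecture\\ for asymptotic expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Asymptotic expanders; coarse Baum--Connes conjecture; ghost projection; coarse embedding at infinity; geometric property (T).}

\begin{abstract}
Khukhro, Li, Vigolo and Zhang proved that asymptotic expanders violate the coarse Baum--Connes conjecture if they admit a fibred coarse embedding into Hilbert space. We show that it suffices for the balls far from a base point to embed uniformly. We then show that this hypothesis cannot be dropped, even around a single vertex of each graph: there are expanders that \emph{satisfy} the coarse Baum--Connes conjecture. In fact, every sequence of finite connected graphs of bounded degree is a coarse deformation retract of a sequence of expanders with geometric property (T), and the two sequences have the same reduced and maximal assembly maps.
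\end{abstract}

\maketitle

\section{Introduction}

This paper asks to what extent expansion forces the coarse Baum--Connes conjecture to fail. We prove that it does so under a purely local hypothesis, and that on its own it places no restriction on the assembly map. The first result uses groupoids. The second comes from an elementary construction with graphs.

\subsection{Expanders as counterexamples}
Let $X$ be the coarse disjoint union of finite metric spaces $X_n$ of uniformly bounded geometry. The coarse Baum--Connes conjecture predicts that the assembly map
\[
\mu_X\colon KX_*(X)\longrightarrow K_*(C^*(X))
\]
is an isomorphism. When the $X_n$ are expanders, the averaging projection $P_X$ gives a non-compact ghost projection in the Roe algebra $C^*(X)$. Higson \cite{H99} and Higson--Lafforgue--Skandalis \cite{HLS} used it to disprove surjectivity for certain box spaces. Willett and Yu \cite{WY1} treated graphs of large girth and, more generally, graphs with asymptotically faithful covers having uniform operator norm localisation. Finn-Sell \cite{FS} treated spaces with a fibred coarse embedding into Hilbert space in the sense of \cite{CWY}. Using their structure theorem for the asymptotic expanders of \cite{LNSZ}, Khukhro, Li, Vigolo and Zhang then proved the following.

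\begin{thm*}[{\cite[Theorem D]{KLVZ}}]
If $X$ admits a fibred coarse embedding into Hilbert space and contains a weakly embedded sequence of asymptotic expanders of uniformly bounded geometry, then $\mu_X$ is injective but not surjective.
\end{thm*}

Later work relaxed the expansion condition further \cite{LSZ} and clarified the relation between Roe algebras and quasi-local algebras \cite{Oz,LZZ,FLZ}. However, all the non-surjectivity results above need a second hypothesis besides expansion. For a general expander, the argument of \cite{HLS} gives only an alternative: either $\mu_X$ is not surjective, or a certain boundary assembly map is not injective. This leaves two questions. How far can the second hypothesis be weakened? Can it be removed, so that every expander is a counterexample?

\subsection{A local hypothesis suffices}
The following notion is due to Deng, Guo, Wang and Zhang \cite{DGWZ}.

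\begin{de*}
A bounded geometry space $X$ \emph{coarsely embeds at infinity} into Hilbert space if there are unbounded non-decreasing functions $\rho_\pm\colon[0,\infty)\to[0,\infty)$ with the following property. For every $r>0$ and all but finitely many $x\in X$, there is a map $\phi$ from $B(x,r)$ to a Hilbert space such that
\[
\rho_-(d(y,y'))\le\|\phi(y)-\phi(y')\|\le\rho_+(d(y,y'))\qquad(y,y'\in B(x,r)).
\]
\end{de*}

A fibred coarse embedding provides such maps and also requires them to agree on overlaps up to isometries. Here no compatibility is required. The condition is strictly weaker: a box space of a group $\Gamma$ satisfies it exactly when $\Gamma$ coarsely embeds into Hilbert space \cite{DGWZ}, whereas a fibred coarse embedding forces $\Gamma$ to have the Haagerup property \cite{CWW}.

\begin{alphthm}[Theorem~\ref{thm:local}]\label{A}
If $X$ coarsely embeds at infinity into Hilbert space, then $\mu_X$ is injective. If $X$ also contains a weakly embedded sequence of asymptotic expanders of uniformly bounded geometry, then $\mu_X$ is not surjective.
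\end{alphthm}

For box spaces this is in essence known from \cite{H99,HLS,STY}, but Theorem~\ref{A} needs neither a group nor a sequence of covers. The proof adapts the convexity argument of Higson \cite{H00} and Skandalis--Tu--Yu \cite{STY}, in the groupoid form developed by B\"onicke \cite{Bo}.

\subsection{The hypothesis cannot be removed}
Our main result answers the second question in the negative. We write $C^*_{\max}$ and $C^*_q$ for the maximal Roe algebra and the quasi-local algebra.

\begin{alphthm}[Theorem~\ref{thm:universal}]\label{B}
Let $\{Z_n\}$ be any sequence of finite connected graphs of uniformly bounded degree. There is a sequence of expanders $\{X_n\}$ with geometric property (T), and there are isometric embeddings $Z_n\subseteq X_n$, such that the inclusion $Z\subseteq X$ of coarse disjoint unions induces isomorphisms on
\[
KX_*(-),\quad K_*(C^*(-)),\quad K_*(C^*_{\max}(-))\quad\text{and}\quad K_*(C^*_q(-)).
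\]
In particular, it identifies the reduced and maximal assembly maps of $Z$ with those of $X$.
\end{alphthm}

\begin{alphcor}[Corollary~\ref{cor:true}]\label{C}
There are uncountably many pairwise coarsely inequivalent sequences of expanders that have geometric property (T) and satisfy both the coarse Baum--Connes conjecture and its maximal version.
\end{alphcor}

To our knowledge, these are the first expanders known to satisfy the coarse Baum--Connes conjecture. A variant shows how close to optimal Theorem~\ref{A} is. Recall that products of two trees coarsely embed into Hilbert space with universal control functions.

\begin{alphthm}[Theorem~\ref{thm:sharp}]\label{D}
There is a sequence of expanders $\{X_n\}$ with base vertices $o_n$ that satisfies the coarse Baum--Connes conjecture and has the following property. For every $r$ there is an $R$ such that every $r$-ball in $X_n$ centred at distance at least $R$ from $o_n$ is isometric to a ball in a product of two trees.
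\end{alphthm}

The idea is to stack expanders of geometrically increasing sizes into a mapping telescope. Most vertices lie near the top, which makes the telescope an expander. At the same time, sliding down the telescope contracts it to a point through $1$-Lipschitz maps, so the coarse homotopy invariance of Higson and Roe \cite{HR} applies. The closest earlier phenomenon that we know is the vanishing in $K$-theory of the Dru\c{t}u--Nowak projection of a unified warped cone \cite{LVZ,KSV}. Those cones are infinite connected spaces, and they can still violate the conjecture \cite{KSV}.

\begin{rmk}
It is stated in \cite[Section 7]{WY2} that the maximal assembly map fails to be surjective for every space of graphs with geometric property (T). Corollary~\ref{C} shows that this statement needs an extra hypothesis. The argument given there applies Atiyah's $\Gamma$-index theorem as in \cite[Section 6]{WY1}, where an asymptotically faithful sequence of covers is assumed. Box spaces have such covers by an infinite graph and are unaffected. Our graphs do not (Remark~\ref{rmk:covers}).
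\end{rmk}

\subsection*{Overview}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:local} proves Theorem~\ref{A}. The next three sections are independent of it and use no groupoids. Section~\ref{sec:contr} shows that contractions preserve $K$-theory, Section~\ref{sec:tel} constructs the telescopes and proves their spectral gap, and Section~\ref{sec:ex} deduces the remaining results. Section~\ref{sec:qu} discusses what is left open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
All metric spaces are discrete and have bounded geometry. A \emph{coarse disjoint union} $X=\bigsqcup_n X_n$ of non-empty finite metric spaces carries a metric that extends the given ones and satisfies $d(X_n,X_m)\to\infty$ as $n+m\to\infty$ with $n\neq m$. We call the $X_n$ its \emph{blocks}. A \emph{coarse map} is a finite-to-one map that sends pairs at bounded distance to pairs at bounded distance. Graphs are identified with their vertex sets, equipped with the path metric; loops and repeated edges are discarded.

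Finite connected graphs $X_n$ of uniformly bounded degree with $|X_n|\to\infty$ are \emph{expanders} if the non-zero eigenvalues of their Laplacians are bounded away from $0$. Finite metric spaces $E_n$ with $|E_n|\to\infty$ are \emph{asymptotic expanders} if for every $\alpha>0$ there are $c,R>0$ such that, whenever $A\subseteq E_n$ and $\alpha|E_n|\le|A|\le|E_n|/2$, more than $c|A|$ points outside $A$ lie within distance $R$ of $A$. Uniformly Lipschitz maps $g_n\colon E_n\to X$ form a \emph{weak embedding} if $\sup_x|g_n^{-1}(B(x,R))|/|E_n|\to0$ for every $R$.

\subsection{Roe algebras and assembly maps}
We refer to \cite{WYb} for background, and to \cite{GWY} for the maximal Roe algebra. Fix a separable infinite-dimensional Hilbert space $H$. Let $\C[X]$ be the $*$-algebra of bounded finite propagation operators on $\ell^2(X;H)$ with compact matrix entries. Its norm closure is $C^*(X)$ and its enveloping $C^*$-algebra is $C^*_{\max}(X)$. The algebra $C^*_q(X)$ consists of the bounded operators $T$ with compact entries that are \emph{quasi-local}, meaning that $\|\chi_AT\chi_B\|\to0$ uniformly as $d(A,B)\to\infty$. An operator is a \emph{ghost} if its entries tend to $0$ in norm at infinity.

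All three algebras contain the compact operators $\K=\K(\ell^2(X;H))$ as an ideal, and bounded operators of finite propagation are multipliers of all three. A coarse map $g$ acts on their $K$-theory, and on that of their quotients by $\K$, through $\Ad V$. Here $V$ is any isometry that \emph{covers} $g$, in the sense that $V(\delta_x\otimes H)\subseteq\delta_{g(x)}\otimes H$ for all $x$.

The coarse $K$-homology is $KX_*(X)=\varinjlim_d K_*(\Rips_d(X))$. The assembly maps $\mu_X$ and $\mu_X^{\max}$, with values in $K_*(C^*(X))$ and $K_*(C^*_{\max}(X))$, are natural for coarse maps. We use asymptotic expansion only through the following result.

\begin{thm}[{\cite[Section 6]{KLVZ}}]\label{thm:ghost}
If a coarse disjoint union $X$ contains a weakly embedded sequence of asymptotic expanders of uniformly bounded geometry, then $C^*(X)$ contains a non-compact ghost projection.
\end{thm}

\begin{lem}\label{lem:block}
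Let $X$ be a coarse disjoint union and $T\in C^*_q(X)$. Then $T-\sum_n\chi_{X_n}T\chi_{X_n}$ is compact. If $T\in\C[X]$, this operator has finite support.
\end{lem}

\begin{proof}
The second claim is clear. The operator in question is four times the average of $\chi_AT\chi_{X\smallsetminus A}$, where $A$ is a uniformly random union of blocks. By quasi-locality, its compression to $\bigsqcup_{n>N}X_n$ tends to $0$ in norm as $N\to\infty$. Since $\chi_FT$ and $T\chi_F$ are compact for finite $F$, the first claim follows.
\end{proof}

\subsection{Geometric property (T)}
Let $X$ be a coarse disjoint union of finite connected graphs of uniformly bounded degree with $|X_n|\to\infty$. Let $\cR$ be the $*$-algebra of bounded block-diagonal operators of finite propagation on $\ell^2(X)$. It contains the graph Laplacian $\Delta$. The space $X$ has \emph{geometric property (T)} \cite{WY2,WY3} if there is a $c>0$ such that the spectrum of $\Delta$ lies in $\{0\}\cup[c,\infty)$ in every unital $*$-representation of $\cR$. The same condition for the single representation $\ell^2(X)$ says that the $X_n$ are expanders.

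\subsection{Groupoids}
Let $\partial G(X)$ be the restriction of the coarse groupoid of $X$ to $\partial\beta X=\beta X\smallsetminus X$, and put $A_\partial=\ell^\infty(X,\K(H))/c_0(X,\K(H))$. By \cite[Section 4]{STY}, \cite{HLS} and \cite[Section 2]{FSW}, there is a commutative diagram with exact top row
\begin{equation}\label{eq:ladder}
\begin{CD}
K_*(\K) @>>> KX_*(X) @>>> \Ktop_*(\partial G(X);A_\partial)\\
@| @VV{\mu_X}V @VV{\mu_\partial}V\\
K_*(\K) @>>> K_*(C^*(X)) @>{\sigma_*}>> K_*(A_\partial\rtimes_r\partial G(X)).
\end{CD}
\end{equation}
The restriction homomorphism $\sigma$ vanishes on ghosts.

A kernel $k$ on a set is of \emph{negative type} if it has the form $k(a,b)=\|\phi(a)-\phi(b)\|^2$ for a map $\phi$ into a real Hilbert space. Such kernels form a convex set that is closed under pointwise limits. A function $\psi$ on a groupoid is of negative type if $(g,h)\mapsto\psi(gh^{-1})$ is of negative type on each source fibre.

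Let $\G$ be a second countable Hausdorff \'etale groupoid with compact unit space. We quote three facts.
\begin{itemize}
\item[(G1)] If $Y$ is a compact $\G$-space and $B$ is a $\G\ltimes Y$-algebra, then the assembly maps of $\G$ and of $\G\ltimes Y$ with coefficients in $B$ are canonically identified \cite[Section 4]{STY}.
\item[(G2)] If $\G$ carries a continuous proper function of negative type, then its assembly map is an isomorphism for all separable coefficients \cite{Tu}.
\item[(G3)] Suppose that the unit space is totally disconnected. Let $\iota\colon B\to B'$ be a morphism of separable $\G$-algebras whose restriction to each compact open subgroupoid is an equivariant homotopy equivalence. Then $\iota$ induces an isomorphism $\Ktop_*(\G;B)\to\Ktop_*(\G;B')$. This is a special case of \cite[Theorem B]{Bo}.
\end{itemize}
As usual, the assembly map with non-separable coefficients is the direct limit of the assembly maps for the separable invariant subalgebras.

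\section{Spaces that embed at infinity}\label{sec:local}

The local embeddings of a space need not be compatible with one another, but their squared distance functions can be averaged. This is enough to control the boundary assembly map.

\begin{prop}\label{prop:boundary}
If $X$ coarsely embeds at infinity into Hilbert space, then $\mu_\partial$ is injective.
\end{prop}

\begin{proof}
Replacing $d$ by $\lceil d\rceil$ and adjusting $\rho_\pm$, we may assume that the metric is integer-valued and that $\rho_+(0)=0$. Choose radii $r(x)$ tending to infinity with $x$, and maps $\phi_x$ on $B(x,r(x))$ with control functions $\rho_\pm$.

\emph{Step 1: a second countable model.} For each $R\in\N$, the pairs of distinct points at distance at most $R$ split into finitely many matchings, and each matching defines an involution of $X$. Let $\Lambda$ be the countable group generated by all these involutions. Its elements have bounded displacement, and for each $R$ there is a finite set $F_R\subseteq\Lambda$ with $B(x,R)\subseteq F_Rx$ for all $x$. For $\lambda,\lambda'\in\Lambda$ put
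\[
d_{\lambda,\lambda'}(x)=d(\lambda x,\lambda'x),\qquad
\kappa_{\lambda,\lambda'}(x)=\|\phi_x(\lambda x)-\phi_x(\lambda'x)\|^2 .
\]
These functions are bounded and are defined for all but finitely many $x$, so they give elements of $C(\partial\beta X)$. Choose a unital $\Lambda$-invariant subalgebra $C(\Omega)\subseteq C(\partial\beta X)$ that contains all of them and is generated by countably many projections. Then $\Omega$ is compact, metrisable and totally disconnected, and each $d_{\lambda,\lambda'}$ is locally constant on $\Omega$.

Let $\G$ be the quotient of $\Lambda\ltimes\Omega$ in which the arrows $(\lambda,u)$ and $(\lambda',u)$ with source $u$ are identified when $d_{\lambda,\lambda'}(u)=0$. This is a clopen condition, so $\G$ is a second countable Hausdorff \'etale groupoid. The same construction over $\partial\beta X$ gives $\partial G(X)$, and therefore $\partial G(X)=\G\ltimes\partial\beta X$ (compare \cite[Section 3]{STY}). Note that
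\begin{equation}\label{eq:compact}
\{[\lambda,u]\in\G\mid d_{\lambda,1}(u)\le R\}\ \text{ is compact},
\end{equation}
because it is closed and lies in the image of $F_R\times\Omega$. By (G1) and passage to the direct limit, it suffices to show that the assembly map of $\G$ is injective for every separable $\G$-algebra $B$.

\emph{Step 2: the space of kernels.} Let $Y$ be the set of pairs $(u,k)$, where $u\in\Omega$ and $k$ is a kernel of negative type on $\Lambda$ satisfying
\begin{equation}\label{eq:kernel}
\rho_-(d_{\lambda,\lambda'}(u))^2\le k(\lambda,\lambda')\le\rho_+(d_{\lambda,\lambda'}(u))^2\qquad(\lambda,\lambda'\in\Lambda).
\end{equation}
It is compact and metrisable in the product topology, and the projection $\alpha\colon Y\to\Omega$ has convex fibres. The formula $\tau(u)=(u,(\kappa_{\lambda,\lambda'}(u))_{\lambda,\lambda'})$ defines a continuous section of $\alpha$. Indeed, each condition defining $Y$ is closed, involves finitely many elements of $\Lambda$, and holds at all but finitely many $x\in X$.

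The group $\Lambda$ acts on $Y$, affinely on fibres, by
\[
\gamma(u,k)=(\gamma u,\gamma k),\qquad(\gamma k)(\lambda,\lambda')=k(\lambda\gamma,\lambda'\gamma).
\]
If $d_{\gamma,\gamma'}(u)=0$, then $d_{\lambda\gamma,\lambda\gamma'}(u)=0$ for all $\lambda$, so $k(\lambda\gamma,\lambda\gamma')=0$ by \eqref{eq:kernel}. As $\sqrt k$ is a pseudometric, this gives $\gamma k=\gamma'k$. Hence the action descends to $\G$.

On the arrow $[\gamma,u]$ of $\G\ltimes Y$ with source $(u,k)$, define $\psi=k(\gamma,1)$. This function is well defined and continuous. If $g,g'$ are the arrows with source $(u,k)$ given by $\gamma,\gamma'$, then
\[
\psi(gg'^{-1})=(\gamma'k)(\gamma\gamma'^{-1},1)=k(\gamma,\gamma'),
\]
so $\psi$ is of negative type. It is proper by \eqref{eq:compact} and \eqref{eq:kernel}. By (G1) and (G2), the assembly map of $\G$ with coefficients in the pull-back $\alpha^*B$ is an isomorphism.

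\emph{Step 3: averaging the section.} Let $\iota\colon B\to\alpha^*B$ be the canonical morphism, and let $\F\subseteq\G$ be a compact open subgroupoid. The range map of $\F$ is a finite covering of $\F^{(0)}$. Writing $\F^u$ for its fibre over $u$ and $s$ for the source map, we obtain a continuous $\F$-equivariant section
\[
\tau_\F(u)=\frac1{|\F^u|}\sum_{g\in\F^u}g\,\tau(s(g))\qquad(u\in\F^{(0)}).
\]
The straight-line homotopy in each fibre deforms $\alpha^{-1}(\F^{(0)})$ equivariantly onto this section. So evaluation along $\tau_\F$ is an $\F$-equivariant homotopy inverse for the restriction of $\iota$. By (G3), $\iota$ induces an isomorphism on $\Ktop_*(\G;-)$. The composite
\[
\Ktop_*(\G;B)\longrightarrow K_*(B\rtimes_r\G)\longrightarrow K_*(\alpha^*B\rtimes_r\G)
\]
is therefore an isomorphism by naturality and Step 2. Its first map is thus injective.
\end{proof}

The passage from $\mu_\partial$ to $\mu_X$ follows \cite{HLS,FSW}.

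\begin{thm}\label{thm:local}
Let $X$ be a coarse disjoint union that coarsely embeds at infinity into Hilbert space. Then $\mu_X$ is injective, and its image does not contain the class of any non-compact ghost projection. In particular, $\mu_X$ is not surjective if $X$ contains a weakly embedded sequence of asymptotic expanders of uniformly bounded geometry.
\end{thm}

\begin{proof}
Put $\K_n=\K(\ell^2(X_n;H))$, and let $C_b\subseteq\prod_n\K_n$ be the block-diagonal subalgebra of $C^*(X)$. By Lemma~\ref{lem:block}, $C^*(X)/\K=C_b/\bigoplus_n\K_n$. Ranks on blocks show that $K_0(\bigoplus_n\K_n)\to K_0(C_b)$ is injective, so the index map of this extension vanishes. By naturality the index map $K_1(C^*(X)/\K)\to K_0(\K)$ also vanishes. Hence $K_*(\K)\to K_*(C^*(X))$ is injective. Together with Proposition~\ref{prop:boundary}, diagram \eqref{eq:ladder} shows that $\mu_X$ is injective.

Suppose that $Q$ is a ghost projection and $[Q]=\mu_X(x)$. Since $\sigma(Q)=0$ and $\mu_\partial$ is injective, $x$ comes from $K_0(\K)$. So $[Q]$ vanishes in $K_0(\prod_n\K_n/\bigoplus_n\K_n)$. The image of $Q$ in this quotient lifts to a sequence of finite rank projections, whose ranks must then be eventually zero. Thus $Q$ is compact. The last assertion follows from Theorem~\ref{thm:ghost}.
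\end{proof}

A \emph{limit} of a sequence of vertex-transitive graphs is a rooted graph $L$ such that, along some subsequence and for every $r$, the rooted $r$-balls of the graphs are eventually isomorphic to that of $L$.

\begin{cor}\label{cor:transitive}
Let $\{X_n\}$ be connected vertex-transitive graphs of uniformly bounded degree that form a sequence of asymptotic expanders. If some limit coarsely embeds into Hilbert space, then $\mu_X$ is not surjective.
\end{cor}

\begin{proof}
The union $X'$ of the corresponding subsequence coarsely embeds at infinity, so $\mu_{X'}$ is not surjective. Collapse every block outside the subsequence to a point of the next block in the subsequence. This is a coarse retraction $X\to X'$, so surjectivity of $\mu_X$ would imply that of $\mu_{X'}$.
\end{proof}

\section{Contractions and \texorpdfstring{$K$}{K}-theory}\label{sec:contr}

\begin{de}
A finite metric space $X$ \emph{contracts onto} a subset $Z$ if there is a $1$-Lipschitz map $f\colon X\to X$ that moves every point by at most $1$, fixes $Z$ pointwise, and satisfies $f^h(X)=Z$ for some $h\ge1$.
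\end{de}

No bound is imposed on $h$. For $KX_*$ and $C^*$, the next result is an instance of coarse homotopy invariance \cite{HR}. We include the Eilenberg swindle because it is short and applies to all three algebras.

\begin{prop}\label{prop:contr}
Let $X=\bigsqcup_nX_n$ be a coarse disjoint union, and suppose that each $X_n$ contracts onto $Z_n$. Then the inclusion $i$ of $Z=\bigsqcup_nZ_n$ induces isomorphisms on $KX_*$ and on the $K$-theory of $C^*$, $C^*_{\max}$ and $C^*_q$.
\end{prop}

\begin{proof}
Let $f_n$ and $h_n$ be as in the definition, and put $f=\bigsqcup_nf_n$. The map $f^\infty=\bigsqcup_nf_n^{h_n}\colon X\to Z$ is coarse, and $f^\infty\circ i$ is the identity.

\emph{$K$-homology.} Fix $d$. For $N$ large, $\Rips_d(X)$ is the disjoint union of the finite complexes $\Rips_d(\bigsqcup_{n\le N}X_n)$ and $\Rips_d(X_n)$, $n>N$. Take $d'\ge d+1$ so large that $\bigsqcup_{n\le N}X_n$ spans a simplex of $\Rips_{d'}(X)$. For every $t\geq0$, the simplicial maps $f^t,f^{t+1}\colon\Rips_d(X_n)\to\Rips_{d'}(X_n)$ are contiguous. Hence the inclusion $\Rips_d(X)\to\Rips_{d'}(X)$ is homotopic to $i\circ f^\infty$. The homotopy keeps each of the finite complexes within the span of its own vertices, so it is proper. Thus $i\circ f^\infty$ induces the identity on $KX_*(X)$.

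\emph{The algebras.} Let $\cA$ be one of the three algebras of $X$. Since $i$ induces an isomorphism on $K_*(\K)$, by the five lemma it suffices to show that $i\circ f^\infty$ induces the identity on $K_*(\cA/\K)$.

Choose isometries $S_{x,t}$ of $H$ with pairwise orthogonal ranges, for $x\in X$ and $t\ge0$, and put
\[
V_t(\delta_x\otimes\xi)=\delta_{f^t(x)}\otimes S_{x,t}\xi .
\]
The $V_t$ are isometries with pairwise orthogonal ranges, and $V_t$ covers $f^t$. The isometry $V_\infty=\sum_nV_{h_n}\chi_{X_n}$ covers $i\circ f^\infty$. For a block-diagonal operator $T=\bigoplus_nT_n$ define
\[
\Phi(T)=\sum_n\sum_{t=0}^{h_n-1}V_tT_nV_t^*,\qquad
\Psi(T)=\sum_n\sum_{t=1}^{h_n}V_tT_nV_t^*.
\]
These are $*$-homomorphisms. Only finitely many terms occur on each block, so they preserve compactness of entries, and compactness. Every $f_n^t$ is $1$-Lipschitz, so they do not increase propagation and they preserve quasi-locality. By Lemma~\ref{lem:block} they induce endomorphisms of $\cA/\K$; for $C^*_{\max}(X)$ this uses the universal property.

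The partial isometry $W=\sum_{t\ge0}V_{t+1}V_t^*$ has propagation at most $1$, so it is a multiplier of $\cA$. It satisfies $W^*W\Phi(T)=\Phi(T)$ and $W\Phi(T)W^*=\Psi(T)$. Hence $\Phi_*=\Psi_*$ on $K_*(\cA/\K)$. On the other hand,
\[
\Ad V_0+\Psi=\Phi+\Ad V_\infty ,
\]
and each side is a sum of two orthogonal homomorphisms. Therefore $(\Ad V_\infty)_*=(\Ad V_0)_*$, which is the identity.
\end{proof}

\section{Telescopes of expanders}\label{sec:tel}

\subsection{The construction}
\begin{de}
Let $q\ge2$. A \emph{$q$-tower} consists of connected graphs $L_0=\{o\},L_1,L_2,\dots$ that form a sequence of expanders, together with $1$-Lipschitz maps $\pi\colon L_{k+1}\to L_k$ whose fibres all have exactly $q$ elements.
\end{de}

Fix a $q$-tower. Let $Z$ be a finite connected graph with base vertex $z_0$, write $|z|=d(z,z_0)$, and let $h\ge1$ be an integer with $h\ge\max_z|z|$. The \emph{telescope} $X(Z,h)$ has vertex set
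\[
\{(z,v)\mid z\in Z,\ v\in L_k,\ |z|+k\le h\}.
\]
We call $k$ the \emph{level} of $(z,v)$ and $h-k$ its \emph{depth}. There are three kinds of edges between these vertices:
\begin{itemize}
\item $(z,v)\sim(z,v')$ when $v\sim v'$ in some $L_k$;
\item $(z,v)\sim(z,\pi v)$ when $v\ne o$;
\item $(z,v)\sim(z',v)$ when $z\sim z'$ in $Z$.
\end{itemize}
The telescope is connected, and its degree is bounded in terms of the tower and the degree of $Z$. We identify $Z$ with $Z\times\{o\}$. The vertices of depth $0$ form the \emph{top} $\{z_0\}\times L_h$. When $Z$ is a point we write $X(h)$.

\begin{lem}\label{lem:contracts}
The graph $Z$ is isometrically embedded in $X(Z,h)$, and $X(Z,h)$ contracts onto it.
\end{lem}

\begin{proof}
Put $f(z,v)=(z,\pi v)$ for $v\ne o$, and $f(z,o)=(z,o)$. This map moves vertices by at most $1$ and sends an edge of each kind to an edge or a vertex. Its $h$-th power is a $1$-Lipschitz retraction onto the subgraph $Z$.
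\end{proof}

\subsection{The spectral gap}
In this subsection $X_n=X(Z_n,h_n)$, where $h_n\to\infty$, the graphs $Z_n$ have degree at most $D$, and $q>D+1$. Let $\chi_j\in\cR$ be the characteristic function of the vertices of depth $j$. For $T\in\cR$, let $T\one\in\ell^\infty(X)$ be its function of row sums.

We need a standard observation (compare \cite{WY3}). Take finitely many permutations of a set, and let $T$ be a matrix with bounded entries supported on the graphs of finitely many words $w$ in them. Then $T=\sum_wa_wu_w$, where the $a_w$ are bounded functions and the $u_w$ are the permutation operators. The row sums are given by $\sum_wa_w$, so
\begin{equation}\label{eq:words}
T\one=0\quad\Longrightarrow\quad T=\sum_wa_w(u_w-1).
\end{equation}
Split the edges of $X$ into finitely many matchings, with associated involutions $u_i$. Then $\Delta=\frac12\sum_i(1-u_i)^*(1-u_i)$, and \eqref{eq:words} applies to every element of $\cR$. Hence for each $T\in\cR$ with $T\one=0$ there is a constant $C_T$ such that, in every unital $*$-representation,
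\begin{equation}\label{eq:energy}
\|T\xi\|\le C_T\|\Delta^{1/2}\xi\| .
\end{equation}

The next lemma transfers a spectral gap from the top to the whole telescope.

\begin{lem}\label{lem:gap}
Let $\cV$ be a unital $*$-representation of $\cR$. Suppose that $p\le\chi_0$ is a projection on $\cV$ and $C>0$ is a constant such that:
\begin{itemize}
\item[(a)] $\|\chi_0\xi-p\xi\|\le C\|\Delta^{1/2}\xi\|$ for all $\xi\in\cV$;
\item[(b)] $Tp=0$ for all $T\in\cR$ with $T=T\chi_0$ and $T\one=0$.
\end{itemize}
Then the spectrum of $\Delta$ on $\cV$ lies in $\{0\}\cup[c,\infty)$, where $c>0$ depends only on $X$ and $C$.
\end{lem}

\begin{proof}
For each $z\in Z_n$ other than the base vertex, choose a neighbour $\bar z$ with $|\bar z|=|z|-1$, and put $\bar z_0=z_0$. If $(z,v)$ has positive depth and $\pi u=v$, then $(\bar z,u)$ is a vertex of $X_n$. Its depth is one less, and its distance from $(z,v)$ is at most $2$. So we may define $M\in\cR$ by
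\[
(M\xi)(z,v)=\frac1q\sum_{\pi u=v}\xi(\bar z,u)
\]
at vertices of positive depth, and $M\xi=0$ on the top. Then $M\chi_j=\chi_{j+1}M$ and $M\one=\one-\chi_0$.

The map $z\mapsto\bar z$ is at most $(D+1)$-to-one, so we can partition each $Z_n$ into $D+1$ sets on which it is injective. Splitting the rows of $M$ accordingly gives $M=\sum_{a=0}^DM_a$ with $M_a^*M_b=0$ for $a\ne b$. Distinct rows of $M_a$ have disjoint supports, so $qM_aM_a^*$ is a projection. Hence, on $\cV$,
\[
\|M\|\le\theta:=\sqrt{(D+1)/q}<1 .
\]
Put $E=(1-M)^{-1}p$. For $\xi\in\cV$ we have
\[
(1-M)(\xi-E\xi)=(1-\chi_0-M)\xi+(\chi_0\xi-p\xi).
\]
The operator $1-\chi_0-M$ has zero row sums. By \eqref{eq:energy} and (a),
\begin{equation}\label{eq:poincare}
\|\xi-E\xi\|\le C'\|\Delta^{1/2}\xi\|,
\end{equation}
where $C'$ depends only on $X$ and $C$.

We claim that $\Delta E=0$. For $J\geq 1$ put $E_J=\sum_{j=0}^JM^j\chi_0\in\cR$ and $\chi_{<J}=\sum_{j<J}\chi_j$. Then $E_J\one$ is the characteristic function of the vertices of depth at most $J$. An edge changes the depth by at most $1$, so $\chi_{<J}\Delta E_J$ has zero row sums. By (b), $\chi_{<J}\Delta E_Jp=0$. Since $M^j\chi_0=\chi_jM^j$, it follows that
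\[
\Delta E_Jp=(1-\chi_{<J})\Delta E_Jp=(1-\chi_{<J})\Delta(M^{J-1}+M^J)p .
\]
The right-hand side has norm at most $2\|\Delta\|\theta^{J-1}$, and $E_Jp\to E$ in norm. This proves the claim.

If $\xi\perp\ker\Delta$, the claim and \eqref{eq:poincare} give $\|\xi\|\le\|\xi-E\xi\|\le C'\|\Delta^{1/2}\xi\|$. So we may take $c=C'^{-2}$.
\end{proof}

\begin{prop}\label{prop:expander}
The telescopes $X_n$ form a sequence of expanders.
\end{prop}

\begin{proof}
Take $\cV=\ell^2(X)$, and let $p$ be the projection onto the functions that are supported on the tops and constant on each of them. Condition (b) is immediate. Condition (a) holds because the tops are subgraphs of the $X_n$ isomorphic to the expanders $L_{h_n}$.
\end{proof}

\section{Expanders satisfying the conjecture}\label{sec:ex}

\subsection{The Margulis tower}
We use a three-dimensional version of the graphs of Margulis \cite{Ma} and Gabber--Galil \cite{GG}. Let $S$ be the set of affine maps of $\Z^3$ of the form
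\[
x\mapsto x+e_i\qquad\text{or}\qquad x\mapsto x+(x_j+\varepsilon)e_i\quad(i\ne j,\ \varepsilon\in\{0,1\}).
\]
It generates $\Gamma=\Z^3\rtimes\SL_3(\Z)$, which has property (T) \cite[Section 1.7]{BHV}. Fix $m\ge2$, and let $L_k=(\Z/m^k\Z)^3$ with edges $x\sim sx$ for $s\in S$. Since $\Gamma$ acts transitively, the $L_k$ are expanders. Define $\pi\colon L_{k+1}\to L_k$ by $\pi(x)=\lfloor x/m\rfloor$, coordinate by coordinate.

\begin{lem}\label{lem:margulis}
This is an $m^3$-tower, and for $x,y\in L_{k+1}$ we have
\begin{equation}\label{eq:lift}
d(x,y)\le3m\,\bigl(d(\pi x,\pi y)+1\bigr).
\end{equation}
\end{lem}

\begin{proof}
The map $\pi$ is well defined and $m^3$-to-one. For integers $a,b$ and $\varepsilon\in\{0,1\}$, both
\[
\Big\lfloor\frac{a+1}m\Big\rfloor-\Big\lfloor\frac am\Big\rfloor
\qquad\text{and}\qquad
\Big\lfloor\frac{a+b+\varepsilon}m\Big\rfloor-\Big\lfloor\frac am\Big\rfloor-\Big\lfloor\frac bm\Big\rfloor
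\]
lie in $\{0,1\}$. So $\pi$ is $1$-Lipschitz.

Each edge $x\sim sx$ of $L_k$ is the image of an edge $y\sim sy$ of $L_{k+1}$. Take $y=mx+(m-1)e_i$ for a generator of the first kind, and $y=mx+\varepsilon(m-1)e_i$ for one of the second kind. Each fibre of $\pi$ has diameter at most $3(m-1)$. Lifting a geodesic edge by edge now gives \eqref{eq:lift}.
\end{proof}

\begin{thm}\label{thm:universal}
Let $\{Z_n\}$ be finite connected graphs of degree at most $D$. Choose $m\geq2$ with $m^3>D+1$, and positive integers $h_n\ge\operatorname{diam}(Z_n)$ with $h_n\to\infty$. Then the telescopes $X_n=X(Z_n,h_n)$ over the Margulis tower are expanders with geometric property (T). The inclusions $Z_n\subseteq X_n$ are isometric, and $Z\subseteq X$ induces isomorphisms on $KX_*$ and on the $K$-theory of $C^*$, $C^*_{\max}$ and $C^*_q$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:contracts} and Propositions~\ref{prop:contr} and~\ref{prop:expander}, only geometric property (T) remains to be proved.

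The action of $\Gamma$ on the tops gives a homomorphism $\gamma\mapsto u_\gamma$ into the unitary group of $\chi_0\cR\chi_0$. Given a unital $*$-representation $\cV$ of $\cR$, let $p$ be the projection onto the $\Gamma$-invariant vectors in $\chi_0\cV$. We check the hypotheses of Lemma~\ref{lem:gap} with a constant independent of $\cV$.

If $\kappa$ is a Kazhdan constant for $(\Gamma,S)$, then
\[
\|\chi_0\xi-p\xi\|\le\kappa^{-1}\max_{s\in S}\|(u_s-\chi_0)\xi\| .
\]
The operators $u_s-\chi_0$ have zero row sums, so (a) follows from \eqref{eq:energy}.

For (b), suppose that $(z_0,v)$ and $(z_0,v')$ lie in the top of $X_n$ and are joined in $X_n$ by a path of length at most $R\in\N$. This path stays at depth at most $j=\min(R,h_n)$. Forgetting the $Z_n$-coordinate and projecting the path to $L_{h_n-j}$ gives $d(\pi^jv,\pi^jv')\le R$. Applying \eqref{eq:lift} $j$ times bounds the distance from $v$ to $v'$ in $L_{h_n}$ in terms of $R$ and $m$ alone.

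Now let $T\in\cR$ satisfy $T=T\chi_0$ and $T\one=0$. The operator $T^*T$ lies in $\chi_0\cR\chi_0$ and has zero row sums. By the previous paragraph, it is supported on the graphs of finitely many elements of $\Gamma$. By \eqref{eq:words}, it is a finite sum $\sum_\gamma a_\gamma(u_\gamma-\chi_0)$. Hence $T^*Tp=0$, and so $Tp=0$.
\end{proof}

\begin{cor}\label{cor:true}
There are uncountably many pairwise coarsely inequivalent sequences of expanders with geometric property (T) for which $\mu_X$ and $\mu_X^{\max}$ are isomorphisms. For these spaces, $C^*(X)\subseteq C^*_q(X)$ also induces an isomorphism on $K$-theory.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:universal} with $m=2$ and each $Z_n$ a point. The space $Z$ coarsely embeds into Hilbert space, so $\mu_Z$ is an isomorphism \cite{Yu}. The algebra $\C[Z]$ is an increasing union of $C^*$-algebras, so $C^*_{\max}(Z)=C^*(Z)$. Lemma~\ref{lem:block} gives $C^*_q(Z)=C^*(Z)$. The isomorphisms for $X$ follow by naturality.

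Let $\{h_n\}$ enumerate $\{2^j\mid j\in J\}$, where $J$ runs through an uncountable family of infinite subsets of $\N$ with pairwise finite intersections. A coarse equivalence between coarse disjoint unions of connected graphs of bounded degree matches all but finitely many blocks bijectively, and changes their cardinalities by a bounded factor. Since $8^h\le|X(h)|<2\cdot8^h$, distinct sets $J$ give inequivalent spaces.
\end{proof}

\begin{rmk}\label{rmk:covers}
In these examples, $f^\infty$ carries the averaging projection to a projection of rank one at each point of $Z$. So $[P_X]$ is the image under $\mu_X$ of the class given by one vertex in each graph. By the proof of Theorem~\ref{thm:local}, $\mu_\partial$ is not injective: it is the second case of the alternative in \cite{HLS} that occurs.

The contraction also shows that the fundamental group of $X(h)$ is normally generated by loops of length at most $4$. Hence every connected cover of $X(h)$ that is isometric on balls of radius $2$ is trivial.
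\end{rmk}

\subsection{The congruence tower}
Now let $\Gamma_k$ be the kernel of $\SL_2(\Z)\to\SL_2(\Z/3^{k+1}\Z)$, and put $\Gamma=\Gamma_0$. This is a finitely generated free group; fix a basis $S$. Let $L_k=\Gamma/\Gamma_k$ with edges $v\sim sv$ for $s\in S$, and let $\pi$ be the quotient map. By Selberg's theorem the $L_k$ are expanders \cite[Chapter 4]{Lu}, so they form a $27$-tower.

\begin{thm}\label{thm:sharp}
The telescopes $X_n=X(n)$ over the congruence tower are expanders that satisfy the coarse Baum--Connes conjecture. For every $r\in\N$ there is an $R$ such that every $r$-ball in $X_n$ centred at distance at least $R$ from $o$ is isometric to a ball in a product of two trees.
\end{thm}

\begin{proof}
The first claim follows from Lemma~\ref{lem:contracts} and Propositions~\ref{prop:contr} and~\ref{prop:expander}, as in Corollary~\ref{cor:true}.

Let $A$ be the Cayley tree of $\Gamma$, with edges $g\sim sg$. Let $A_n$ be the tree formed by the edges $v\sim\pi v$ of $X_n$; the group $\Gamma$ acts on it by left multiplication. Give $A\times A_n$ the $\ell^1$-metric. The map
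\[
\varphi\colon A\times A_n\to X_n,\qquad\varphi(g,v)=gv,
\]
is $1$-Lipschitz, and every path in $X_n$ lifts, starting from any lift of its first vertex. The fibres of $\varphi$ are the orbits of the isometric action $\gamma(g,v)=(g\gamma^{-1},\gamma v)$. So distances in $X_n$ are distances between orbits.

Choose $j$ such that $\Gamma_j$ contains no non-trivial element of length at most $4r$, and put $R=j+2r$. Let $v\in L_k$ with $k=d(v,o)\ge R$, and suppose that $\gamma$ moves $(1,v)$ by at most $4r$. Then $|\gamma|\le4r$, and $\gamma$ fixes $\pi^{2r}v$. Since $\Gamma_{k-2r}$ is normal, $\gamma\in\Gamma_{k-2r}\subseteq\Gamma_j$, and hence $\gamma=1$. It follows that $d(y,\gamma y')>2r\ge d(y,y')$ for all $y,y'$ in the $r$-ball around $(1,v)$ and all $\gamma\ne1$. Thus $\varphi$ maps this ball isometrically onto $B(v,r)$.
\end{proof}

\begin{rmk}
The tops $L_n$ form a box space of a free group, which violates the conjecture by \cite{WY1}. The telescope $X_n$ is obtained from $L_n$ by attaching fewer than $|L_n|/26$ new vertices.
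\end{rmk}

\section{Questions and comments}\label{sec:qu}

Theorem~\ref{B} transfers any behaviour of the assembly map from graphs to expanders. For instance, the recent preprint \cite{OAI} announces a coarse disjoint union of connected graphs of bounded degree whose maximal assembly map is not rationally injective. Granting that result, Theorem~\ref{B} gives expanders with geometric property (T) for which neither assembly map is rationally injective. None of our proofs depends on it.

Telescopes are far from homogeneous, and we do not know whether this is necessary.

\begin{qu}
Is there a sequence of vertex-transitive expanders that satisfies the coarse Baum--Connes conjecture?
\end{qu}

By Corollary~\ref{cor:transitive}, no limit of such a sequence could coarsely embed into Hilbert space. Finally, embeddability at infinity is a sufficient condition, and we have not characterised the spaces for which the ghost obstruction works.

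\begin{qu}
For which asymptotic expanders does $[P_X]$ lie in the image of $\mu_X$?
\end{qu}

\end{document}
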